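\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\MAJ}{\mathrm{MAJ}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}

\title{Shallower Sorting Networks\\ and Explicit Monotone Circuits for Majority}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the depth of monotone circuits for majority and of sorting networks, both with binary operations and with operations of arity $k$.

For majority we construct, in deterministic polynomial time, a monotone circuit of size $O(n^2)$ and depth $18\log_2 n+O(1)$. The construction does not use the AKS network. It improves the bound $O(\log_2^{5/3}n)$ of Dobrokhotova-Maikova, Kozachinskiy and Podolskii, and its constant is about a hundred times smaller than the one known from sorting networks.

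For comparators of arity $k$ we construct sorting networks of depth $(18+o(1))\log_k n+O(1)$ for all $n\ge k$, and of depth $(6+o(1))\log_k n+O(1)$ when $k$ is large compared to $n$. The best previous constant was Chv\'atal's $48$, and the known lower bound is $2$. For ordinary sorting networks we lower the leading constant from Chv\'atal's $1830$ to $497$.
\end{abstract}

\section{Introduction}

A comparator takes several cells of an array and rewrites their contents in non-decreasing order. A $k$-sorting network is a fixed sequence of layers, each made of disjoint comparators with at most $k$ cells, that sorts every input. Its depth is the number of layers, and for $k=2$ it is called a sorting network. On Boolean inputs each output of a comparator is a threshold function, and the middle output of the network is the majority function $\MAJ_n$. So a sorting network yields a monotone circuit for majority (with AND and OR gates of fan-in $2$) of the same depth.

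Batcher's sorting networks~\cite{Batcher} have depth about $\frac12\log^2 n$. Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} reached depth $O(\log n)$ with a very large constant. Paterson~\cite{Paterson} brought the constant below $6100$, and Seiferas~\cite{Seiferas} simplified the analysis. The best bound we know of is $1830\log n-O(1)$, from Chv\'atal's notes~\cite{Chvatal} of 1992. The best lower bound is about $3.27\log n$~\cite{Kahale}.

For majority, Valiant~\cite{Valiant} showed by a probabilistic argument that depth $5.3\log n+O(1)$ suffices; see~\cite{HMP} for a partial derandomization. Call a construction \emph{explicit} if it runs in deterministic polynomial time. Explicit circuits of logarithmic depth come from the AKS network, or from the simpler selection networks of Jimbo and Maruoka~\cite{JM}, which were designed to have small size. We know of no stated depth constant below $1830$ for such circuits. Dobrokhotova-Maikova, Kozachinskiy and Podolskii~\cite{DKP24} avoided the AKS machinery and obtained an explicit circuit of depth $O(\log^{5/3}n)$.

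For general $k$, Parker and Parberry~\cite{PP} gave networks of depth $4\log_k^2n$. This was improved in~\cite{DKP24} to $(2+o(1))\log_k^2n$, provided that $\log k=\omega(\log\log n)$. Chv\'atal~\cite{Chvatal} proved the bound $(48+o(1))\log_kn+115$. Every $k$-sorting network has depth at least $2\log_kn-O(1)$~\cite{DKP23}.

\paragraph*{Our results.}
The first result is an explicit circuit whose depth is within a factor $3.4$ of Valiant's bound.

\begin{theorem}\label{thm:maj}
There is an explicit monotone circuit for $\MAJ_n$ of size $O(n^2)$ and depth $18\log n+O(1)$.
\end{theorem}

Like Valiant's formula, the circuit amplifies the bias of the input. It does so exactly: no wire is discarded during amplification, and every round multiplies the bias by the same integer. With threshold gates of fan-in $k$ the same construction has depth $(4+o(1))\log_kn+O(1)$ (Theorem~\ref{thm:threshold}).

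Next we turn to sorting.

\begin{theorem}\label{thm:ksort}
Let $n\ge k\ge2$.
\begin{enumerate}
\item[(a)] There is an explicit $k$-sorting network of depth $(18+o(1))\log_kn+O(1)$, where $o(1)$ depends only on $k$ and tends to $0$ as $k\to\infty$.
\item[(b)] If $\log k=\omega(\sqrt{\log n\log\log n})$, there is an explicit $k$-sorting network of depth $(6+o(1))\log_kn+O(1)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sort}
For every $n$ there exists a sorting network of depth at most $497\log n+3654$.
\end{theorem}

Theorem~\ref{thm:sort}, like the bounds of Paterson and Chv\'atal, uses random wiring. All three theorems are improvements for large $\log_k n$; we do not claim that the constructions are practical.

The proofs share one operation: take a table with sorted columns, permute each row, and sort the columns again. This operation is used in~\cite{Chvatal}. We bound the disorder after it in terms of the disorder before it, so that it becomes more accurate as the array gets closer to sorted. For Theorems~\ref{thm:ksort}(a) and~\ref{thm:sort} we also take from~\cite{AKS,Paterson,Chvatal,Seiferas} the idea of moving bags of cells up and down a tree, with misplaced entries weighted exponentially. We define the bags by a closed formula and analyze them with a single potential. Theorems~\ref{thm:maj} and~\ref{thm:ksort}(b) do not use this tree.

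Section~\ref{sec:prelim} collects standard tools, and Section~\ref{sec:mix} analyzes the basic operation. The circuit for majority is in Section~\ref{sec:maj}, the sorting networks are in Section~\ref{sec:sort}, and the remaining gaps are discussed in Section~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $\log$ is binary. For $f\colon[N]\to\mathbb R$ let $\avg f$ be its average, $\|f\|=(\avg f^2)^{1/2}$ and $\sd(f)=\|f-\avg f\|$. Note that $\sd$ satisfies the triangle inequality and does not increase when $f$ is replaced by its averages over blocks of equal size.

\subsection{Comparator Networks}

By the zero-one principle~\cite{Knuth} it suffices to sort $0/1$-inputs. Ones placed in the last cells never move, so we may pad an array with ones and delete these cells afterwards. We may also permute the cells in a fixed way between layers and at the output. Indeed, renaming the cells layer by layer gives an ordinary network that sorts up to a fixed permutation. That permutation is the identity, because an ordinary network does not change the input $1,\dots,n$.

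Following~\cite{DKP24}, a $0/1$-array is \emph{$s$-sorted} if it consists of zeros, then at most $s$ arbitrary entries, then ones. Part (b) of the next lemma is a standard multiway form of odd-even merging; compare~\cite{Batcher,PP}.

\begin{lemma}\label{lem:merge}
(a) If $2s\le k$, two layers of arity $k$ sort all $s$-sorted arrays.

(b) If $r=\lfloor k/(2p)\rfloor\ge2$, then $2\lceil\log_rn\rceil$ layers of arity $k$ sort all arrays of length $n$ that are concatenations of at most $p$ sorted lists.
\end{lemma}

\begin{proof}
(a) Sort consecutive blocks of length $2s$, and then the blocks shifted by $s$. Entries outside the unsorted interval never move, and in one of the layers this interval lies in a single block.

(b) Each residue class of positions modulo $r$ is again a concatenation of at most $p$ sorted lists. Sort the classes recursively and in parallel. The zeros of the input fill at most $p$ intervals, so the numbers of zeros in two classes differ by at most $p$. Hence the array is now $pr$-sorted, and we apply (a).
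\end{proof}

\subsection{Known Constructions}

\begin{theorem}[\cite{Batcher}]\label{thm:batcher}
There is an explicit sorting network on $2^\kappa$ inputs of depth $\kappa(\kappa+1)/2$.
\end{theorem}

A \emph{threshold gate} tests whether at least a given number of its inputs are $1$. Inputs of a gate may repeat and may be constants. Every threshold gate of fan-in $m$ is a restriction of $\MAJ_{2m+1}$.

\begin{theorem}[\cite{Valiant}]\label{thm:valiant}
The function $\MAJ_m$, and hence every threshold gate of fan-in $m$, has a monotone formula of depth $5.3\log m+O(1)$.
\end{theorem}

We use this only for constant $m$, so it does not affect explicitness. We also need bipartite Ramanujan multigraphs, in the following form.

\begin{theorem}[\cite{MSS,Cohen}]\label{thm:ram}
For all $N\ge1$ and $b\ge3$ one can find, in time polynomial in $N$ and $b$, permutations $\sigma_0,\dots,\sigma_{b-1}$ of $[N]$ such that $\sd(\sum_if\circ\sigma_i)\le2\sqrt b\,\sd(f)$ for all $f\colon[N]\to\mathbb R$.
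\end{theorem}

\subsection{Approximate Majority}

The next lemma is the usual error reduction by expanders (compare~\cite{HMP}), combined with the second phase of Valiant's argument. We include the proof because we need the constant.

\begin{lemma}\label{lem:approx}
Let $D\ge2$. There is an explicit circuit with $O(Dn)$ threshold gates of fan-in $1024D$ and depth at most $\log_Dn+2$ that computes $\MAJ_n$ whenever at least $\frac{24}{25}$ of the inputs agree. Each gate can be replaced by a monotone formula of depth $2\log D+O(1)$.
\end{lemma}

\begin{proof}
Repeat the inputs cyclically to get $N$ bits, where $N\ge2n$ is the least such power of $D$. At most $\frac32\cdot\frac1{25}<\frac1{16}$ of them are wrong. We show how to divide $N$ by $D$ in one layer, keeping the wrong fraction at most $\frac1{16}$. The last remaining bit is then correct.

Let $f$ be the indicator of the wrong bits, so $\sd(f)\le\frac14$. Apply Theorem~\ref{thm:ram} with $b=1024$. The function $\frac1b\sum_if\circ\sigma_i$ has average at most $\frac1{16}$ and standard deviation at most $\frac1{64}$. Split $[N]$ into blocks of size $D$, and for each block feed the bits at positions $\sigma_i(c)$, for all $i$ and all $c$ in the block, to a majority gate. By Chebyshev's inequality, at most $\frac1{16}$ of the gates have more than $\frac18$ of their inputs wrong.

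So a gate with $M=1024D$ inputs has to be correct only when $\frac78$ of them agree. Let $F_0$ be a random input variable, and let $F_{j+1}$ be the AND of two ORs of independent copies of $F_j$. The error probabilities satisfy $p_0\le\frac18$ and $p_{j+1}\le4p_j^2$, so $p_j<2^{-2^j}$. Take $j=\lceil\log M\rceil$ and apply the union bound over all inputs.
\end{proof}

\section{Mixing Sorted Columns}\label{sec:mix}

We store a function $z\colon[N]\to\{0,\dots,K\}$ in unary, as a table with $K$ rows and $N$ sorted columns: the entry in row $j$ and column $c$ is $\one[z(c)\ge j]$. Given permutations $\pi_1,\dots,\pi_K$ of $[N]$, we permute row $j$ by $\pi_j$. The new column sums are
\[
Tz(c)=\sum_{j=1}^K\one[z(\pi_j(c))\ge j].
\]
The map $T$ is monotone and $\avg Tz=\avg z$. The next lemma says that deviations of order $w$ in $z$ turn into deviations of order about $\sqrt w$ in $Tz$.

\begin{lemma}[Mixing]\label{lem:mix}
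There is a non-decreasing integer function $\Lambda(K)=2^{O(\sqrt{\log K})}$ with the following property. For all $N\ge1$ and $K\ge2$ one can find $\pi_1,\dots,\pi_K$ in time polynomial in $N$ and $K$ such that for all $z\colon[N]\to\{0,\dots,K\}$ and $a\in\{0,\dots,K\}$,
\[
\sd(Tz)\le\Lambda(K)\sqrt{\avg|z-a|}.
\]
\end{lemma}

\begin{proof}
First we make every interval of rows an expander. Let $s=\max(2,\lceil\sqrt{\log K}\rceil)$ and $b=2^s$, so that $b^s\ge K$. Take $\sigma_i$ from Theorem~\ref{thm:ram} and put $P_if=f\circ\sigma_i$. If $j-1$ has base-$b$ digits $j_1,\dots,j_s$, most significant first, let $Q_j=P_{j_1}\cdots P_{j_s}$. Define $\pi_j$ by $Q_jf=f\circ\pi_j$, and write $Q_J=\sum_{j\in J}Q_j$.

If $J$ is a block of $b^i$ indices obtained by fixing the first $s-i$ digits, then $Q_J=P_{j_1}\cdots P_{j_{s-i}}(P_0+\dots+P_{b-1})^i$. This operator multiplies $\sd$ by at most $(2\sqrt b)^i\le2^s\sqrt{|J|}$. Any interval $J\subseteq[K]$ is a disjoint union of at most $2bs$ such blocks. So, with $\lambda=2bs2^s$,
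\begin{equation}\label{eq:interval}
\sd(Q_Jf)\le\lambda\sqrt{|J|}\,\sd(f).
\end{equation}

Now write
\[
Tz=a+\sum_{j>a}Q_j\one[z\ge j]-\sum_{j\le a}Q_j\one[z<j].
\]
We bound the first sum by a dyadic decomposition, as in the Rademacher--Menshov inequality. Let $u=\max(z-a,0)$. For $0\le i\le\log K$ and odd $v\le K$ put
\[
S_{i,v}=\{c:\lfloor u(c)/2^i\rfloor=v\},\qquad J_{i,v}=\{a+(v-1)2^i+1,\dots,a+v2^i\},
\]
and $p_{i,v}=|S_{i,v}|/N$. By the binary expansion of $u(c)$, the set $\{a+1,\dots,a+u(c)\}$ is the disjoint union of the $J_{i,v}$ with $c\in S_{i,v}$. Hence the first sum equals $\sum Q_{J_{i,v}}\one_{S_{i,v}}$, taken over non-empty $S_{i,v}$. By~\eqref{eq:interval} and Cauchy--Schwarz, its standard deviation is at most
\[
\lambda\sum_{i,v}\sqrt{2^ip_{i,v}}
\le\lambda\sum_i\Big(\sum_v\frac1v\Big)^{1/2}\Big(\sum_vv2^ip_{i,v}\Big)^{1/2}
\le\lambda(1+\log K)^{3/2}\sqrt{\avg u}.
\]
The second sum is treated in the same way, with $u=\max(a-z,0)$ and intervals going down from $a$. We can take $\Lambda(K)=\lceil2\lambda(1+\log K)^{3/2}\rceil$.
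\end{proof}

A \emph{slab} of height $h$ is a function $z\colon[N]\to\{0,\dots,h\}$ stored in unary. Its \emph{error} with respect to a \emph{target} $a\in\{0,h\}$ is $\avg|z-a|/h$. A function $y\colon[N]\to\{0,\dots,rh\}$ is the sum of its $r$ \emph{slices}
\[
y^{(j)}=\min\big(h,\max(0,y-(j-1)h)\big),\qquad j\in[r].
\]
These are the slabs obtained by cutting the table of $y$ into groups of $h$ rows. We call $[(j-1)h,jh]$ the \emph{range} of $y^{(j)}$.

\begin{lemma}\label{lem:slice}
Let $\mu\in\mathbb R$. Give a slice of $y$ the target $0$ if its range lies in $[\mu,\infty)$, and the target $h$ if its range lies in $(-\infty,\mu]$. Then its error is at most $\avg|y-\mu|/h$. If its range is at distance $\delta>0$ from $\mu$, the error is also at most $\|y-\mu\|^2/\delta^2$.
\end{lemma}

\begin{proof}
In column $c$ the slice differs from its target by at most $\min(h,|y(c)-\mu|)$, and it equals the target unless $|y(c)-\mu|>\delta$.
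\end{proof}

\section{Log-depth Circuit for Majority}\label{sec:maj}

In this section we prove Theorem~\ref{thm:maj} and its version for larger gates.

\begin{theorem}\label{thm:threshold}
For $n\ge k\ge2$ there is an explicit circuit for $\MAJ_n$ with threshold gates of fan-in at most $k$ and depth $(4+o(1))\log_kn+O(1)$, where $o(1)\to0$ as $k\to\infty$.
\end{theorem}

We may assume that $n$ is odd, adding a zero input otherwise. The circuit is monotone, so it is enough to consider inputs $x$ of weight $|x|=(n\pm1)/2$. Fix a large integer $d$ and put
\[
\Lambda=\Lambda(d^3),\qquad H=\lceil1+3\ln d\rceil,\qquad q=100H,\qquad g=q^2d,\qquad h=\Lambda^2g.
\]
Both $g$ and $h$ are $d^{1+o(1)}$, so we may assume $100dh\le d^3$. Note that $\sum_{j\le d^3}1/j\le H$ and $\Lambda\sqrt{dh}=h/q$.

After $t$ rounds the circuit holds a list of slabs $z_j$ of height $h$ with $n$ columns. They come with targets $a_j$ and numbers $\tau_j\ge0$, which do not depend on $x$. We maintain the invariant
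\begin{equation}\label{eq:inv}
\sum_j\avg(z_j-a_j)=s_t:=d^t\,\frac{2|x|-n}{n},\qquad
\avg|z_j-a_j|\le\tau_j^2h,\qquad\sum_j\tau_j\le1.
\end{equation}
Thus $|s_t|=d^t/n$, and the sign of $s_t$ is the answer. We start with two slabs: $z_1(c)=2x_c$ with target $0$, and the constant $z_2=h-1$ with target $h$. We set $\tau_1=\tau_2=\frac12$.

Order the slabs by non-increasing $\tau_j$ and split them into consecutive groups $B_1,B_2,\dots$ of $g$ slabs; the last group may be smaller. Outside $B_1$ we have $\tau_j\le1/g$, so $\sum_{j\notin B_1}\tau_j^2\le1/g$. Therefore
\begin{equation}\label{eq:first}
\Big|\sum_{j\in B_1}\avg(z_j-a_j)-s_t\Big|\le\frac hg=\frac h{q^2d}.
\end{equation}

\begin{lemma}[Amplification]\label{lem:amp}
If~\eqref{eq:inv} holds for $t$ and $|s_t|\le h/(qd)$, then one layer of threshold gates of fan-in at most $dgh$ establishes~\eqref{eq:inv} for $t+1$.
\end{lemma}

\begin{proof}
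The table of $dz_j$ is the table of $z_j$ with each row repeated $d$ times. Take $T$ from Lemma~\ref{lem:mix} with $K=dh$, and put
\[
y_i=\sum_{j\in B_i}T(dz_j),\qquad\mu_i=d\sum_{j\in B_i}a_j,\qquad S_i=\sum_{j\in B_i}\tau_j.
\]
The new slabs are all slices of all $y_i$. Each $y_i(c)$ is a sum of at most $dgh$ available bits, so one layer computes them. Since $\mu_i$ is a multiple of $h$, Lemma~\ref{lem:slice} with $\mu=\mu_i$ assigns a target to every slice of $y_i$, and these targets add up to $\mu_i$. So the first sum in~\eqref{eq:inv} is multiplied exactly by $d$.

It remains to bound the errors. By Lemma~\ref{lem:mix},
\[
\sd(y_i)\le\Lambda\sqrt{dh}\,S_i=hS_i/q.
\]
For each integer $m\ge0$, at most two slices of $y_i$ have their range at distance $mh$ from $\mu_i$, and only $m<dg$ occurs.

Let $i\ge2$. Then $\tau_j\le S_{i-1}/g$ for $j\in B_i$. Each function $T(dz_j)-da_j$ has constant sign, because $da_j\in\{0,K\}$. Hence
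\[
\avg|y_i-\mu_i|\le d\sum_{j\in B_i}\avg|z_j-a_j|\le\frac{dhS_{i-1}^2}{g}=\frac{hS_{i-1}^2}{q^2}.
\]
As $S_i\le S_{i-1}\le1$, this gives $\|y_i-\mu_i\|\le2hS_{i-1}/q$. By Lemma~\ref{lem:slice} we can assign $\tau=S_{i-1}/q$ to the slices with $m=0$, and $\tau=2S_{i-1}/(qm)$ to those with $m\ge1$.

Let $i=1$. By~\eqref{eq:first} we have $|\avg y_1-\mu_1|\le h/q+h/q^2$, so $\|y_1-\mu_1\|\le3h/q$. We can assign $\tau=\frac14\ge\sqrt{3/q}$ for $m=0$, and $\tau=3/(qm)$ for $m\ge1$.

The new numbers $\tau$ add up to at most $\frac12+\frac{6H}q+\frac{2+4H}q\sum_iS_i\le1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:maj} and~\ref{thm:threshold}]
Apply Lemma~\ref{lem:amp} until $|s_t|>h/(qd)$. Since $h/(qd)\le d$, this takes $t\le\log_dn+2$ rounds. Form the group $B_1$ once more and, with $K=100dh$, let
\[
y=\sum_{j\in B_1}T(100dz_j),\qquad\mu=100d\sum_{j\in B_1}a_j.
\]
Lemma~\ref{lem:mix} gives $\sd(y)\le10h/q$. By~\eqref{eq:first}, the number $\avg y-\mu$ has the sign of $s_t$ and absolute value at least $100(h/q-h/q^2)\ge50h/q$. By Chebyshev's inequality, at least $\frac{24}{25}$ of the $n$ bits $\one[y(c)>\mu]$ equal $\MAJ_n(x)$. We feed these bits to the circuit of Lemma~\ref{lem:approx}.

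Altogether we have at most $\log_dn+3$ layers of fan-in at most $100dgh=d^{3+o(1)}$, followed by at most $\log_Dn+2$ layers of fan-in $1024D$. A round multiplies the number of slabs by $d$, so there are never more than $2d^2n$ slabs. Thus the circuit is explicit and has $d^{O(1)}n^2+O(Dn)$ gates.

For Theorem~\ref{thm:maj}, replace the gates by the formulas of Theorem~\ref{thm:valiant} and Lemma~\ref{lem:approx}. A layer of the first kind costs $(15.9+o(1))\log d$, and a layer of the second kind costs $(2+o(1))\log D$. For large enough constants $d$ and $D$ the depth is at most $18\log n+O(1)$.

For Theorem~\ref{thm:threshold}, take $d=k^{1/3-o(1)}$ and $D=\lfloor k/1024\rfloor$. Bounded $k$ is covered by Theorem~\ref{thm:maj}.
\end{proof}

\section{Sorting Network Constructions}\label{sec:sort}

\subsection{Proof Strategy}

In Section~\ref{sec:maj} we knew where the border between zeros and ones should be, and so we knew which slabs to put together. A sorting network has to serve all positions of the border at once. We give two ways to do this.

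In the first, the cells are distributed among bags attached to the nodes of a tree of intervals. The border determines a node of this tree. In every round almost all misplaced entries take one step towards that node, and there misplaced zeros and ones cancel each other. This gives Theorems~\ref{thm:ksort}(a) and~\ref{thm:sort}. In the second, misplaced entries are not brought back. Instead the array is gradually split into several arrays, each with its own border, and these are merged at the end. This gives Theorem~\ref{thm:ksort}(b).

\subsection{Two Layers for One Bag}

We isolate the properties of $T$ that the first construction needs.

\begin{definition}
Let $0<\eps\le\frac12$ and $C\ge1$. Permutations $\pi_1,\dots,\pi_k$ of $[m]$ are \emph{$(\eps,C)$-balanced} if for all $z\colon[m]\to\{0,\dots,k\}$, $a\in\{0,\dots,k\}$ and $U\subseteq[m]$, the quantities
\[
D=\sum_{c\in U}(Tz(c)-\avg z),\qquad W=\sum_{c\in[m]}|z(c)-a|
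\]
satisfy the following conditions.
\begin{enumerate}
\item[(B1)] $D\le\eps W+0.45\,Cm/\eps$.
\item[(B2)] If $z\ge a$ everywhere, then $D\le\eps W+3C|U|/\eps$. If $z\le a$ everywhere, the same bound holds for $-D$.
\end{enumerate}
\end{definition}

The permutations of Lemma~\ref{lem:mix} are $(\eps,C)$-balanced for every $\eps$ and every $C\ge\Lambda(k)^2$, since
\begin{equation}\label{eq:explicit}
|D|\le\sqrt{|U|m}\,\sd(Tz)\le\sqrt{C|U|W}\le\eps W+C|U|/(4\eps).
\end{equation}

Consider a $0/1$-array with a \emph{cut} that splits it into a left and a right part, possibly empty. A cell is \emph{wrong} if it is on the left and holds $1$, or on the right and holds $0$. The \emph{excess} is the number of wrong ones minus the number of wrong zeros. A comparator preserves the excess and does not increase the number of wrong cells.

\begin{lemma}\label{lem:bag}
Suppose that $(\eps,C)$-balanced permutations $\pi_1,\dots,\pi_k$ exist on every finite set. Let $m=\lceil M/k\rceil$ if $M>k$, and $m=0$ otherwise. There is a network of arity $k$ and depth at most $2$ on $M$ cells such that the following holds for every cut and every input with $X$ wrong cells and excess $\Delta$.
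\begin{enumerate}
\item[(a)] All but at most $\eps X$ wrong cells of the output are among the $X+(3C/\eps+2)m$ cells nearest to the cut on their side.
\item[(b)] The output has at most $|\Delta|+2\eps X+(0.9\,C/\eps+1)m$ wrong cells.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M\le k$, use one comparator. Otherwise pad the array with ones to length $mk$ and write it row by row into a table with $m$ columns. Number the rows from the end of the array. The first layer sorts the columns; let $z(c)$ be the number of ones in column $c$. In the second layer, comparator $c$ takes from each row $j$ the cell in column $\pi_j(c)$. It then has ones exactly in the rows $j\le Tz(c)$.

Let $m\nu$ be the number of cells to the right of the cut. Each comparator of either layer contains $\lfloor\nu\rfloor$ or $\lceil\nu\rceil$ of them.

(a) Let the input have $X_1$ wrong ones. Put $a=\lceil\nu\rceil$ and $z^+=\max(z,a)$, so that $\sum_c(z^+(c)-a)\le X_1$ and $Tz\le Tz^+$. Let $\beta=a+X_1/m+3C/\eps$ and $U=\{c:Tz^+(c)>\beta\}$. Since $\avg z^+\le a+X_1/m$, condition (B2) gives $\sum_{c\in U}(Tz^+(c)-\beta)\le\eps X_1$. So at most $\eps X_1$ ones end in the rows $j>\lceil\beta\rceil$. The other rows contain at most $m(\lceil\beta\rceil-\nu)\le X_1+(3C/\eps+2)m$ cells to the left of the cut, and these are the nearest ones. Wrong zeros are handled symmetrically, using $\min(z,\lfloor\nu\rfloor)$.

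(b) Let comparator $c$ of the second layer have $\nu_c$ cells to the right of the cut. The number of wrong cells in the output is
\[
\sum_c|Tz(c)-\nu_c|\le\sum_c|Tz(c)-\avg z|+m|\avg z-\nu|+\sum_c|\nu-\nu_c|.
\]
The second term is $|\Delta|$ and the third is at most $m/2$. The first is $2D$ for $U=\{c:Tz(c)>\avg z\}$. If $a$ is an integer nearest to $\nu$, then $W\le X+m/2$. So (B1) gives $2D\le2\eps X+m/2+0.9\,Cm/\eps$.
\end{proof}

\subsection{Constructing the Sorting Network}

\begin{lemma}\label{lem:tree}
Let $A=2^\alpha\ge8$ and $C\ge1$ be powers of two, $\eps=1/(16A^2)$ and $k=2^{10}CA^6$. If $(\eps,C)$-balanced permutations $\pi_1,\dots,\pi_k$ exist on every finite set, then for every $n$ there is a $k$-sorting network of depth at most $\frac{3\alpha+2}{\alpha^2}\log n+9$. It is explicit if the permutations are.
\end{lemma}

\begin{proof}
Put $b=A^2$, $G=4A$ and $P=AG\ge256$. Then $\eps=1/(4P)$ and $k=64CbP^2$. Assume for now that $n=b^L$ with $L\ge1$.

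\paragraph*{The network.}
Place cell $i$ at the point $i-\frac12$ of $[0,n]$. For $0\le\ell\le L$ let $\Gamma_\ell$ be the set of multiples of $n/b^\ell$. It cuts $[0,n]$ into $b^\ell$ intervals, which are the \emph{nodes} of depth $\ell$ of a $b$-ary tree. Define
\[
r(\ell,t)=4nG^{\ell-1}A^{-t}.
\]
These numbers are integer powers of two. Let $t^*$ be the largest $t$ with $r(L,t)\ge1$.

At time $t\in\{0,\dots,t^*\}$, the \emph{level} of a cell is the least $\ell\in[L]$ such that its distance to $\Gamma_\ell$ is less than $r(\ell,t)$. A node of depth $\ell$ is \emph{active} if $\ell\equiv t\pmod2$. Its \emph{bag} consists of its cells of levels $\ell$ and $\ell+1$. The bags partition the cells. In round $t=0,\dots,t^*-1$ we apply Lemma~\ref{lem:bag} to every bag, with the cells in their natural order. A final layer sorts each node of depth $L-1$.

Consider an active node of depth $\ell$ at time $t<t^*$, and call $r=r(\ell+1,t)$ its \emph{radius}. Note that $r(\ell,t+1)=r/P$ and $r(\ell-1,t)=r/(4P)$. Since $r(j,t+1)\le r(j,t)\le r(j+1,t+1)$ for all $j$, the level of a cell grows by $0$ or $1$ in one step. Hence a cell of the bag \emph{moves} to the bag of the parent if $\ell\ge1$ and its distance to $\Gamma_\ell$ is less than $r/P$. Otherwise it moves to the bag of a child.

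The bag has at most $2br$ cells. Both $2br$ and $k$ are powers of two, so the number $m$ in Lemma~\ref{lem:bag} is at most $2br/k=r/(32CP^2)$. Therefore
\begin{equation}\label{eq:m}
(3C/\eps+2)m\le0.376\,r/P,\qquad(0.9\,C/\eps+1)m\le0.113\,r/P.
\end{equation}

\paragraph*{The potential.}
Fix an input with $\theta$ zeros. The point $\theta$ defines a cut in the array and in every bag, and the excesses of the bags add up to $0$.

Let $\rho_t(\ell)=r(\ell,t)$ if $\ell+t$ is odd, and $\rho_t(\ell)=r(\ell,t+1)$ otherwise. This is increasing in $\ell$ and non-increasing in $t$. So there is an $\ell_t\in\{0,\dots,L-1\}$, non-decreasing in $t$, such that for $\ell\in[L]$
\begin{equation}\label{eq:target}
\dist(\theta,\Gamma_\ell)\ge\rho_t(\ell)/2\quad\Longleftrightarrow\quad\ell\le\ell_t.
\end{equation}
Let $v_t$ be the node of depth $\ell_t$ that contains $\theta$. Write $d(u,v)$ for the distance in the tree, and $X_u$ for the number of wrong cells in the bag of $u$ at time $t$, that is, before round $t$. We claim that
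\begin{equation}\label{eq:pot}
\Psi_t(v_t)\le0.48\,r(\ell_t+1,t),\qquad\text{where}\quad\Psi_t(v)=\sum_{u\text{ active}}X_uG^{d(u,v)}.
\end{equation}
At time $0$ all cells are in the bag of the root, $v_0$ is the root, and $\Psi_0(v_0)\le n$. So~\eqref{eq:pot} holds.

Assume~\eqref{eq:pot} at time $t<t^*$, and put $v=v_t$ and $R=r(\ell_t+1,t)$. The node $v_{t+1}$ is $v$ or its descendant. Passing from a node to its child multiplies the potential by at most $G$ and the right-hand side of~\eqref{eq:pot} by exactly $G$. So it suffices to show that $\Psi_{t+1}(v)\le0.48R/A$.

\paragraph*{Bags other than that of $v$.}
Let $u\ne v$ be an active node of depth $\ell$ and radius $r=RG^{\ell-\ell_t}$, with $X_u\ge1$. We show that after the round all but at most $\eps X_u$ wrong cells of its bag move towards $v$.

\emph{Case 1: $u$ is an ancestor of $v$.} Then $d(u,v)=\ell_t-\ell$, so $X_u\le0.48r$. In particular $r/2$ is an integer. Let $w$ be the child of $u$ that contains $\theta$, and $e$ its left endpoint. By~\eqref{eq:target}, $\theta$ is at distance at least $r/2$ from both endpoints of $w$. So every cell of the bag in $[e+r/P,\theta]$ moves to $w$. All cells in $[e+r/P,e+r/2]$ belong to the bag, and there are at least $r/2-r/P$ of them. The same holds to the right of $\theta$. Since $0.48r+0.376r/P\le r/2-r/P$, the claim follows from Lemma~\ref{lem:bag}(a) and~\eqref{eq:m}.

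\emph{Case 2: $u$ is not an ancestor of $v$.} Then the path to $v$ starts at the parent of $u$, and $d(u,v)\ge\ell_t-\ell+2$. So $X_u\le0.48r/G^2=0.12r/P$. In particular $r/(2P)$ is an integer. By~\eqref{eq:target}, $\theta$ is outside $u$ or at distance less than $r/(2P)$ from an endpoint of $u$. By symmetry assume $\theta>e-r/(2P)$, where $e$ is the right endpoint of $u$.

If the whole bag moves to the parent, we are done. Otherwise $u$ has length at least $2r/P$. Then the $r/(2P)$ cells in $[e-r/P,e-r/(2P)]$ belong to the bag, and they lie to the left of $\theta$. All cells of the bag to the right of $e-r/P$ move to the parent. Since $0.12+0.376<\frac12$, the claim again follows from Lemma~\ref{lem:bag}(a) and~\eqref{eq:m}.

In both cases, with $d=d(u,v)$, the cells of this bag contribute to $\Psi_{t+1}(v)$ at most
\[
X_uG^{d-1}+\eps X_uG^{d+1}=\frac{X_uG^d}{2A}.
\]

\paragraph*{The bag of $v$.}
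Suppose that $v$ is active, and let $\Psi'=\Psi_t(v)-X_v$. All other active nodes are at distance at least $2$ from $v$. As the excesses add up to $0$, the excess of this bag is at most $\Psi'/G^2$ in absolute value. Its cells move to neighbours of $v$. By Lemma~\ref{lem:bag}(b) and~\eqref{eq:m}, they contribute at most
\[
G\Big(\frac{\Psi'}{G^2}+2\eps X_v+\frac{0.113R}{P}\Big)=\frac1A\Big(\frac{\Psi'}4+\frac{X_v}2+0.113R\Big).
\]
Whether or not $v$ is active, we get $A\,\Psi_{t+1}(v)\le\frac34\Psi_t(v)+0.113R\le0.473R$. This proves~\eqref{eq:pot}.

\paragraph*{The last layer.}
We have $r(L,t^*)<A$ and $r(L-1,t^*)<\frac14$. So at time $t^*$ all cells have level $L$, and~\eqref{eq:pot} gives $\Psi_{t^*}(v_{t^*})<G$. If there are wrong cells, they are all in the bag of $v_{t^*}$, and this node has depth $L-1$. The final layer therefore sorts the array.

Finally, $t^*\le(\log n+L\log G)/\alpha=\frac{3\alpha+2}{2\alpha^2}\log n$, and the depth is at most $2t^*+1$. Padding $n$ to a power of $b$ adds at most $2\alpha$ to $\log n$, and hence less than $8$ to this bound.
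\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ksort}(a)]
For large $k$, let $C$ be the least power of two with $C\ge\Lambda(k)^2$, and let $\alpha$ be the largest integer with $2^{10+6\alpha}C\le k$. Then $\alpha=(\frac16-o(1))\log k$, and we apply Lemma~\ref{lem:tree} and~\eqref{eq:explicit}. For the remaining bounded $k$, take the network for a fixed large arity and replace its comparators using Theorem~\ref{thm:batcher}.
\end{proof}

\subsection{Ordinary Sorting Networks}

Random permutations allow us to take $C=1$.

\begin{lemma}\label{lem:random}
Let $\eps=2^{-10}$ and $k=2^{28}$. For every $m$ there are $(\eps,1)$-balanced permutations $\pi_1,\dots,\pi_k$ of $[m]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sort}]
Lemma~\ref{lem:tree} with $\alpha=3$ and $C=1$ gives a $2^{28}$-sorting network of depth at most $\frac{11}9\log n+9$. By Theorem~\ref{thm:batcher}, each layer can be replaced by $406$ layers of binary comparators. It remains to note that $406\cdot\frac{11}9<497$.
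\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
For $m\le1800$ take the cyclic shifts $\pi_j(c)=c+j\bmod m$. Column $c$ then sends $\lfloor z(c)/m\rfloor$ ones to every column, and one more to the columns of some set $I$. Its contribution to $D$ is $|U\cap I|-|U||I|/m$, which is at most $\min(|U|,m/4)$ in absolute value. So $|D|\le\min(1800|U|,450m)$, and both conditions hold.

For $m>1800$ take independent uniformly random permutations. Fix $a$ and a non-empty set $U$, and let $p=|U|/m$ and $\xi_{c,j}=\one[c\in\pi_j(U)]$. Since $\sum_c(\xi_{c,j}-p)=0$ for each $j$, for every $z$ we have
\begin{equation}\label{eq:walk}
D=\sum_c\Big(\sum_{a<j\le z(c)}(\xi_{c,j}-p)+\sum_{z(c)<j\le a}(p-\xi_{c,j})\Big).
\end{equation}

We use two standard facts. The first is the maximal inequality for non-negative supermartingales: if a walk from $0$ has independent steps $\zeta$ with $\E e^{\gamma\zeta}\le1$, where $\gamma>0$, then it ever reaches height $y\ge0$ with probability at most $e^{-\gamma y}$. The second is negative association~\cite{JP}: for the indicators of independent uniformly random subsets of fixed sizes, non-negative non-decreasing functions $f_c$ of disjoint sets of indicators satisfy $\E\prod_cf_c\le\prod_c\E f_c$. For each $j$ we may use either $\pi_j(U)$ or its complement as the subset.

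\emph{Condition (B1).} For each $c$ consider the walk with steps $\xi_{c,j}-p-\eps$ for $j=a+1,a+2,\dots$, and the walk with steps $p-\xi_{c,j}-\eps$ for $j=a,a-1,\dots$. Let $Y_c\ge0$ be the largest height reached by either. By~\eqref{eq:walk}, $D-\eps W\le\sum_cY_c$ for all $z$ simultaneously.

By Hoeffding's lemma we can take $\gamma=8\eps$, so $\Pr[Y_c\ge y]\le2e^{-8\eps y}$. Hence $\E e^{4\eps Y_c}\le\int_0^\infty\min(1,2/x^2)\,dx=2\sqrt2$. The variable $Y_c$ is non-decreasing in $\xi_{c,j}$ for $j>a$ and in $1-\xi_{c,j}$ for $j\le a$. So
\[
\Pr\Big[\sum_cY_c>0.45m/\eps\Big]\le(2\sqrt2)^me^{-1.8m}.
\]
Summing over $a$ and $U$, condition (B1) fails with probability at most $(k+1)e^{-0.06m}<\frac12$.

\emph{Condition (B2).} For $p\ge0.15$ it follows from (B1), applied to $U$ or to its complement. Let $p<0.15$. We treat $z\ge a$; the other case is the same with the rows taken downwards from $a$. By~\eqref{eq:walk},
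\[
D-\eps W=\sum_c\sum_{a<j\le z(c)}(\xi_{c,j}-p-\eps).
\]
The variables $\xi_{c,j}$ with $a<j\le a+1/\eps$ add up to at most $|U|/\eps$. Let $M_c$ be the largest height of the walk with steps $\xi_{c,j}-p-\eps$ for $j>a+1/\eps$, and now put $Y_c=\max(0,M_c-(p+\eps)/\eps)$. Then $D-\eps W\le|U|/\eps+\sum_cY_c$ for all $z\ge a$.

Take $\gamma=\ln(1+\eps/p)\ge\eps/(p+\eps)$. A step $\zeta$ satisfies $\E e^{\gamma\zeta}=(1+\eps)e^{-\gamma(p+\eps)}\le1$. Put $v=\gamma p/\eps$ and $w=\gamma(p+\eps)/\eps\ge1$, so that $w=v+\gamma=ve^\gamma$. For $y\ge0$ we have $\Pr[Y_c>y]\le e^{-w-\gamma y}$, and so $\E e^{\gamma Y_c/2}\le1+e^{-w}$. Moreover,
\[
e^{-w}=\frac v{we^v}\le\frac v{w+v}=\frac v{\gamma\coth(\gamma/2)}\le\frac v2.
\]
Since $mv=\gamma|U|/\eps$, negative association gives
\[
\Pr\Big[\sum_cY_c>2|U|/\eps\Big]\le e^{mv/2-\gamma|U|/\eps}=e^{-\gamma|U|/(2\eps)}.
\]

There are at most $(e/p)^u$ sets of size $u=pm$. Their total failure probability is thus at most $e^{-u\varphi(p)}$, where
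\[
\varphi(p)=\frac{\ln(1+\eps/p)}{2\eps}-\ln\frac ep\ \ge\ \frac1{2(p+\eps)}-\ln\frac ep.
\]
We have $p\varphi'(p)=1-\frac1{2(p+\eps)}<0$ for $p\le0.15$, and $\varphi(0.01)\ge39$, $\varphi(0.05)\ge5$, $\varphi(0.15)\ge0.4$. Recall that $m>1800$. Summing over $u$, over $a$ and over the two cases, we get at most
\[
2(k+1)\Big(\sum_{u\ge1}e^{-39u}+\sum_{u\ge18}e^{-5u}+\sum_{u\ge90}e^{-0.4u}\Big)<e^{21}\cdot e^{-34}<\frac12.
\]
So both conditions hold with positive probability.
\end{proof}

\subsection{Comparators of Large Arity}

We now prove Theorem~\ref{thm:ksort}(b). Fix a large integer $F$ and put
\[
\Lambda=\Lambda(F^3),\qquad H=\lceil1+3\ln F\rceil,\qquad q=100H,\qquad g=qF,\qquad h=(q\Lambda F)^2.
\]
We may assume that $g,h\le F^3$. All slabs below have height $h$.

\begin{definition}
A sequence of slabs $z_1,z_2,\dots$ is \emph{sharp} if it is empty or has a \emph{center} $z_{i^*}$ such that each $z_i$ with $i\ne i^*$ has error at most $1/(i-i^*)^2$. Here the target is $0$ for $i<i^*$ and $h$ for $i>i^*$.
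\end{definition}

The center may depend on the input. A subsequence of a sharp sequence is sharp: if the center is deleted, the nearest remaining slab on either side can replace it.

\begin{lemma}\label{lem:split}
Let $F$ divide $N$. One layer of arity $Fgh$ turns a sequence of slabs with $N$ columns into at most $2(1+\log(Fg))$ sequences of slabs with $N/F$ columns. If the given sequence is sharp, then so are all the new ones.
\end{lemma}

\begin{proof}
Cut the sequence into \emph{windows} of $g$ consecutive slabs; the last may be shorter. Take $T$ from Lemma~\ref{lem:mix} with $K=h$. For window $w$, let $y_w\colon[N/F]\to\mathbb Z$ be obtained by summing $\sum_{i\in w}Tz_i$ over blocks of $F$ columns. Each value $y_w(c)$ is a sum of at most $Fgh$ bits, and each bit is used exactly once. So one layer of comparators produces all slices of all $y_w$.

List the slices of $y_w$ from the highest range to the lowest. The \emph{rank} of a slice is its position counted from the nearer end of this list, starting with $1$. For each parity and each $J\in\{1,2,4,\dots\}$ with $J\le Fg$, form a new sequence: go through the windows of this parity in order and take their slices of rank in $[J,2J)$. A window contributes at most $2J$ slabs.

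Fix a non-empty new sequence, and let $w^*$ be a window of its parity nearest to the old center $i^*$. By Lemma~\ref{lem:mix},
\[
\sd(y_{w^*})\le F\Lambda\sqrt h\,(1+2H)\le3Hh/q\le h/2.
\]
Choose a slice of $y_{w^*}$ whose range contains $\avg y_{w^*}$. By Lemma~\ref{lem:slice}, a slice $j\ge2$ positions away from it has error at most $1/(4(j-1)^2)\le1/j^2$. For $j=1$ this bound is trivial. So the slices of $y_{w^*}$ form a sharp sequence, and so do those that enter the new sequence. We take their center as the new center. If none enter, then $w^*$ is the short last window, and we take the last slab of the new sequence.

Consider a window $w=w^*-2s$ with $s\ge1$; the case $w>w^*$ is symmetric. There are $2s-1$ full windows between $w$ and $w^*$. By the choice of $w^*$, all slabs of $w$ precede $z_{i^*}$ by at least $sg/2$ positions, so they satisfy $\avg z_i\le4h/(sg)^2$. Therefore
\[
\avg y_w\le Fg\,\frac{4h}{(sg)^2}=\frac{4h}{qs^2},\qquad
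\sd(y_w)\le Fg\Lambda\,\frac{2\sqrt h}{sg}=\frac{2h}{qs},\qquad
\|y_w\|\le\frac{6h}{qs}.
\]
Apply Lemma~\ref{lem:slice} with $\mu=0$. The slice $y_w^{(1)}$ has error at most $4/(qs^2)$, and $y_w^{(j)}$ for $j\ge2$ has error at most $36/(qs(j-1))^2$. As $q\ge100$, in both cases the error is at most $1/(4sj)^2$. A slice in the new sequence has $j\ge J$, and it is at most $2J(s+1)\le4sJ$ positions away from the new center. So the new sequence is sharp.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ksort}(b)]
Take the largest $F$ with $Fgh\le k$, so that $F=k^{1/4-o(1)}$. Pad the input to length $hF^u\le Fn$, where $u\le\log_Fn$. The first layer sorts blocks of $h$ cells. This gives a single slab with $F^u$ columns, which is a sharp sequence. Apply Lemma~\ref{lem:split} $u$ times, each time to all current sequences in parallel. We obtain $p\le(2\log k)^u$ sharp sequences of slabs with one column. The assumption on $k$ gives
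\[
\log p=O\Big(\frac{\log n\log\log n}{\log k}\Big)=o(\log k).
\]

A slab with one column and error below $1/h$ equals its target. So each sequence, read as an array, is $(2\sqrt h+1)h$-sorted. This number is $F^{3+o(1)}\le k/2$, so two more layers sort every sequence by Lemma~\ref{lem:merge}(a). Finally, Lemma~\ref{lem:merge}(b) with $r=k^{1-o(1)}$ merges the $p$ lists. The total depth is at most
\[
3+\log_Fn+2\lceil\log_r(Fn)\rceil=(6+o(1))\log_kn+O(1).\qedhere
\]
\end{proof}

\section{Conclusion}\label{sec:concl}

Our bounds have the optimal order of growth, but none of the constants is known to be tight. For majority, the natural goal is an explicit circuit that matches Valiant's $5.3\log n$. We fall short of it mainly because multiplying the bias by $d$ takes gates of fan-in $d^{3+o(1)}$.

For sorting, the main question is whether the lower bound $2\log_kn-O(1)$ of~\cite{DKP23} is asymptotically attained as $k$ grows. We could neither prove nor refute this. A more specific problem is to remove the assumption on $k$ from Theorem~\ref{thm:ksort}(b). It is used only in the last step, where $(2\log k)^{O(\log_kn)}$ sorted lists have to be merged.

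\end{document}
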